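\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumitem,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BD}{\mathbb D}
\newcommand{\BF}{\mathbb F}\newcommand{\BM}{\mathbb M}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\bG}{\mathbf G}\newcommand{\bE}{\mathbf E}\newcommand{\bF}{\mathbf F}
\newcommand{\CA}{\mathcal A}\newcommand{\CE}{\mathcal E}\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}\newcommand{\CO}{\mathcal O}\newcommand{\CP}{\mathcal P}
\newcommand{\CV}{\mathcal V}
\newcommand{\fM}{\mathfrak M}\newcommand{\fS}{\mathfrak S}\newcommand{\fT}{\mathfrak T}
\newcommand{\fm}{\mathfrak m}\newcommand{\fs}{\mathfrak s}
\newcommand{\sS}{\mathscr S}\newcommand{\rK}{\mathrm K}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\der}{\mathrm{der}}\newcommand{\dR}{\mathrm{dR}}
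\newcommand{\loc}{\mathrm{loc}}\newcommand{\ur}{\mathrm{ur}}\newcommand{\pd}{\mathrm{pd}}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{$2$-adic integral models of Shimura varieties\\ without very good embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Yang's theorem \cite{Y1} on $2$-adic integral models of Shimura varieties with parahoric level structure. A congruence for Breuil--Kisin modules shows that the period map from a formal neighborhood to the local model does not decrease distances, and this forces it to be an isomorphism. The argument applies to every prime and every integral Hodge embedding of a parahoric group scheme. It also removes the restriction on factors of type $D^{\mathbb H}$.
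\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Fix a Shimura datum $(\bG,X)$ of abelian type and a prime $p$. Let $E$ be the completion of the reflex field at a place $v|p$. Let $\CG$ be a parahoric group scheme over $\BZ_p$ for $G=\bG_{\BQ_p}$, let $\CG^\ad$ be the corresponding parahoric group scheme for $G^\ad$, and put $\rK_p=\CG(\BZ_p)$. One expects the Shimura variety of level $\rK_p$ to have an integral model over $\CO_E$ with the same singularities as the local model $\BM^\loc_{\CG,\mu}$, where $\mu$ is the Hodge cocharacter.

At hyperspecial level this is a theorem of Kisin \cite{Kis10} and Kim--Madapusi \cite{KM16}. For $p>2$ it is a theorem of Kisin--Pappas \cite{KP18} and Kisin--Pappas--Zhou \cite{KPZ}. They construct a universal deformation of a $p$-divisible group with tensors over a completion of the local model. This construction needs a \emph{very good} Hodge embedding, and much of \cite{KPZ} is devoted to finding such embeddings. Conclusions about the \'etale local structure for other embeddings are obtained there with additional input from the theory of shtukas; see \cite[\S1.3]{KPZ}.

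Yang \cite{Y1} carried the method over to $p=2$ and found very good embeddings in two cases. At levels contained in a hyperspecial subgroup, canonical models in the sense of Pappas--Rapoport \cite{PR24} are also studied by Takaya \cite{Tak} and Madapusi--Youcis \cite{MY}. Our purpose is to prove the main theorem of \cite{Y1} by a direct argument which constructs no deformation with tensors.

\subsection{Main results}
Consider the following two cases.
\begin{enumerate}
\item[(A)] The group $G$ is unramified, and $\rK_p$ lies in a hyperspecial subgroup.
\item[(B)] We have $p=2$ and $\bG=\GU(n-1,1)$, with $n\ge3$ odd, for an imaginary quadratic field in which $2$ ramifies, and the parahoric $\rK_p$ is special.
\end{enumerate}

\begin{thm}\label{thm1}
In Case (A) and in Case (B), the following statements hold.
\begin{enumerate}[label=(\arabic*)]
\item There is a flat normal $\CO_E$-scheme $\sS_{\rK_p}$ with $\bG(\BA_f^p)$-action whose generic fiber is $\Sh_{\rK_p}(\bG,X)=\varprojlim_{\rK^p}\Sh_{\rK_p\rK^p}(\bG,X)$. If $\rK^p$ is sufficiently small, it acts freely, and $\sS_{\rK_p}/\rK^p$ is a flat normal model of $\Sh_{\rK_p\rK^p}(\bG,X)$.
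\item We have $\sS_{\rK_p}(R)=\sS_{\rK_p}(R[1/p])$ for every discrete valuation ring $R$ of mixed characteristic $(0,p)$.
\item There are morphisms of $\CO_E$-schemes
\[\sS_{\rK_p}\xleftarrow{\ \pi\ }\widetilde\sS^{\ad}_{\rK_p}\xrightarrow{\ q\ }\BM^\loc_{\CG,\mu}\]
such that $\pi$ is a $\bG(\BA_f^p)$-equivariant $\CG^\ad$-torsor and $q$ is $\CG^\ad$-equivariant. For sufficiently small $\rK^p$, the map $q$ induces a smooth morphism $\widetilde\sS^\ad_{\rK_p}/\rK^p\to\BM^\loc_{\CG,\mu}$ of relative dimension $\dim G^\ad$.
\item Let $\kappa$ be a finite extension of the residue field of $E$. For each $y\in\sS_{\rK_p}(\kappa)$ there is $z\in\BM^\loc_{\CG,\mu}(\kappa)$ such that the henselizations at $y$ and at $z$ are isomorphic. The same is true for $\sS_{\rK_p}/\rK^p$.
\end{enumerate}
\end{thm}

This contains the main theorem of \cite{Y1}, where Case (A) carries the extra assumptions that $p=2$ and that there is no factor of type $D^{\mathbb H}$. Our $\CG$ and $\CG^\ad$ are written $\CG^\circ$ and $G^{\ad\circ}_{\BZ_p}$ there. Both cases are deduced from the next result.

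\begin{thm}\label{thm2}
Let $p$ be any prime and $(\bG,X)\hookrightarrow(\GSp(V,\psi),S^\pm)$ a Hodge embedding. Assume that $G\to\GL(V_{\BQ_p})$ extends to a closed immersion $\CG\hookrightarrow\GL(\Lambda)$ for some lattice $\Lambda\subset V_{\BQ_p}$. Then the conclusions of Theorem \ref{thm1} hold, and (3) holds also with $\CG$ and $G$ in place of $\CG^\ad$ and $G^\ad$.
\end{thm}

\begin{remark}
\begin{enumerate}
\item We follow two standard conventions. A henselization at a $\kappa$-point is taken with residue field $\kappa$. Freeness in (1) is meant modulo the closure of $Z_\bG(\BQ)\cap\rK_p\rK^p$, which acts trivially already on the generic fiber. That group is trivial for small $\rK^p$ when $Z_\bG(\BQ)$ is discrete in $Z_\bG(\BA_f)$, for instance in the Hodge type case.
\item The models are the usual ones. In the Hodge type case they are normalized closures in Siegel moduli schemes, as in \cite{Y1} and \cite[Theorem 4.5.2]{PR24}. In general their geometric components are quotients of components of Hodge type models.
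\item We do not prove the conjecture of \cite{KPZ} that good embeddings are very good. Neither condition occurs in our argument.
\end{enumerate}
\end{remark}

\subsection{Strategy of the proof}
In the situation of Theorem \ref{thm2}, let $A$ be a completed local ring of the integral model. A basis of de Rham homology on the Siegel space which is horizontal to first order gives a period map $j$ to a Grassmannian, and $j$ preserves distances. This basis need not respect the Hodge tensors. After correcting it by a matrix $h\in\GL(\Lambda)(A)$ we get a map $\eta=h^{-1}j$ to the local model.

The main observation is that $h$ is a strict contraction: if two $\CO_L$-points agree modulo $\varpi^n$ in the Siegel space, then their Hodge tensors agree modulo $\varpi^{n+1}$. To see this, we join the points by a family over $\CO_L[[T]]$ in which they are the fibers $T=0$ and $T=\varpi^n$. The two maps $W[[u,T]]\to W[[u]]$ given by $T\mapsto0$ and $T\mapsto u^n$ both commute with Frobenius. Hence the two Breuil--Kisin modules, and their Frobenius invariant tensors, agree modulo $u^n$. De Rham homology is a Frobenius pullback, which improves $u^n$ to $u^{pn}$. It follows that $\eta$ does not decrease distances. Such a map is finite and birational, hence an isomorphism because the local model is normal.

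This argument replaces the following parts of the proof in \cite{Y1}: the deformation theory of Dieudonn\'e displays at $p=2$, the connection isomorphism, adapted deformations, the construction of good embeddings, the tangent space computations of \cite[\S4]{KPZ}, the description of parahorics as tame fixed points, and the explicit equations of the unitary local models. We keep the following inputs of that proof: the functors of Lau and Kisin (Theorems \ref{thm-lau} and \ref{thm-kisin}), the theorem of Blasius--Wintenberger, Ansch\"utz's extension theorem, the existence of local models, and in Case (B) the description of the group scheme $\CG$ in \cite{Y2}.

Several of the tools are borrowed. Controlling invariant tensors modulo $u^n$ is Dwork's trick, as used in \cite[\S1.5]{Kis10} and \cite{KM16}. Bases that are horizontal to first order appear in \cite[Chapter 3]{RZ96}. Families over $\CO_L[[T]]$ and the extension of de Rham tensors by normality are used in \cite[3.2.17, 4.2.6]{KP18}. Our passage to abelian type follows the ideas of \cite{Del79}, \cite[\S3]{Kis10} and \cite[\S4.6]{KP18}, with a single linear map in place of the twisting of abelian varieties. We give it in full, so that no argument written for odd $p$ has to be rechecked at $p=2$.

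\subsection{Organization}
The congruence is proved in \S\ref{sec-BK}. In \S\ref{sec-loc} we recall local models and prove the isomorphism criterion. Theorem \ref{thm2} is proved in \S\ref{sec-hodge}, Case (A) in \S\ref{sec-ab}, and Case (B) in \S\ref{sec-unitary}.

\subsection*{Notations}
We put $k=\overline\BF_p$, $W=W(k)$ and $K_0=W[1/p]$. The completed maximal unramified extension of $E$ is $\breve E$, with ring of integers $\breve\CO$. The letter $L$ denotes a finite extension of $\breve E$, and $\varpi$ a uniformizer of $L$. For a finite locally free module $M$, we write $M^\otimes$ for the direct sum of the modules obtained from $M$ by duals, tensor products, and symmetric and exterior powers. We fix an isomorphism $\overline\BQ_p\simeq\BC$ inducing $v$, and view all Shimura varieties over the resulting completions of their reflex fields.

\section{Breuil--Kisin modules and a congruence for tensors}\label{sec-BK}

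\subsection{The functors of Lau and Kisin}
Let $\CE(u)$ be the Eisenstein polynomial of $\varpi$ over $W$, scaled to have constant term $p$. Put $\fS=W[[u]]$ and $\fS'=W[[u,T]]$, with the Frobenius lifts $\varphi(u)=u^p$, $\varphi(T)=T^p$. Thus $\fS/\CE=\CO_L$ and $\fS'/\CE=\CO_L[[T]]$. For $\fT\in\{\fS,\fS'\}$, let $\fT^\pd$ be the $p$-adically completed divided power envelope of $(\CE)$.

We work with homology. For an abelian scheme $B$, we let $\BD(B)$ and $H_1^\dR(B)$ be the linear duals of its contravariant Dieudonn\'e crystal and of $H^1_\dR(B)$. The Frobenius of $\BD(B)$ is then defined after inverting $p$.

\begin{thm}[Lau]\label{thm-lau}
Let $\fT\in\{\fS,\fS'\}$. An abelian scheme $B$ over $\fT/\CE$ functorially determines a finite free $\fT$-module $\fM(B)$, an isomorphism $\varphi^*\fM(B)[1/\CE]\simeq\fM(B)[1/\CE]$, and an isomorphism
\begin{equation}\label{eq-cris}
\varphi^*\fM(B)\otimes_\fT\fT^\pd\simeq\BD(B)(\fT^\pd)
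\end{equation}
compatible with Frobenius. These data commute with base change along $\varphi$-equivariant maps of $\fS$-algebras $\fS'\to\fS$.
\end{thm}

Up to duality, this is \cite[Corollary 5.4, Theorem 6.6, Proposition 7.1]{Lau14} for the $p$-divisible group of $B$, and it holds for all $p$. The base change property is part of the construction. Indeed, the module and \eqref{eq-cris} are obtained by unique descent along the canonical maps from $\fT$ and $\fT^\pd$ to Witt vectors of $\fT/\CE$, and these maps are natural in $(\fT,\varphi,\CE)$.

\begin{thm}[{\cite[Theorem 1.2.1]{Kis10}, \cite[Theorem 2.12]{KM16}}]\label{thm-kisin}
There is a tensor functor $\fM$ from lattices in crystalline representations of $\Gal(\overline L/L)$ to finite free Breuil--Kisin modules over $\fS$, compatible with duals and with symmetric and exterior powers. For an abelian scheme $B$ over $\CO_L$ we have $\fM(T_pB)=\fM(B)$. If $s\in(T_pB)^\otimes$ is Galois invariant, then the image of $\varphi^*\fM(s)$ in $H_1^\dR(B)^\otimes$ under \eqref{eq-cris} corresponds to $s$ under the $p$-adic comparison isomorphism.
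\end{thm}

The functor $\fM$ becomes exact on the punctured spectrum of $\fS$; cf.\ \cite[Theorem 3.3.2]{KP18}. Indeed, the cohomology of the image of an exact sequence vanishes at the prime $(p)$ by Fontaine's theory of \'etale $\varphi$-modules, and it is free after inverting $p$ by \cite[Proposition 4.3]{BMS18}.

Let $B$ be an abelian scheme over $\CO_L$ and let $\fs\in\fM(B)^\otimes$ be Frobenius invariant. Specializing $\varphi^*\fs$ in \eqref{eq-cris} at $u=\varpi$ and at $u=0$ gives its \emph{de Rham} and \emph{crystalline realizations}
\[\fs_\dR\in H_1^\dR(B)^\otimes,\qquad \fs_0\in\BD(B_k)(W)^\otimes.\]
They correspond under the Berthelot--Ogus isomorphism $\BD(B_k)(W)\otimes_WL\simeq H_1^\dR(B_L)$ of \cite{BO83}. Indeed, that isomorphism is the value at $u=\varpi$ of the Frobenius equivariant trivialization of $\BD(B)(\fS^\pd)[1/p]$, and a Frobenius invariant tensor is constant in this trivialization.

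\subsection{The congruence}

\begin{prop}\label{prop-key}
Let $B$ be an abelian scheme over $\CO_L[[T]]$. Let $e$ be a basis of $H_1^\dR(B)$ in which the matrix of the Gauss--Manin connection vanishes modulo $(\varpi,T)$. Fix $n\ge1$, and let $B_1$ and $B_2$ be the fibers at $T=0$ and $T=\varpi^n$. Let $\fs_i\in\fM(B_i)^\otimes$, $i=1,2$, be Frobenius invariant tensors with the same crystalline realization. Then the coordinates of $\fs_{1,\dR}$ and $\fs_{2,\dR}$ with respect to $e$ are congruent modulo $\varpi^{n+1}$.
\end{prop}

\begin{proof}
Choose a basis $b$ of $\fM(B)$ and let $C(u,T)$ be the matrix of Frobenius, which is invertible over $\fS'[1/\CE]$. The maps $T\mapsto0$ and $T\mapsto u^n$ commute with $\varphi$, so $b$ induces bases of $\fM(B_1)$ and $\fM(B_2)$. In these bases the $\fs_i$ are vectors with entries in $W[[u]]$. They agree modulo $u$ by assumption, and
\[\fs_1=C(u,0)\cdot\varphi(\fs_1),\qquad \fs_2=C(u,u^n)\cdot\varphi(\fs_2).\]
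Over $K_0[[u]]$, where $\CE$ is a unit, the two matrices are invertible and congruent modulo $u^n$. Hence a congruence $\fs_1\equiv\fs_2$ modulo $u^m$ implies one modulo $u^{\min(pm,n)}$. It follows that $\fs_1\equiv\fs_2$ modulo $u^n$, in $K_0[[u]]$ and therefore in $W[[u]]$. So $\varphi(\fs_1)\equiv\varphi(\fs_2)$ modulo $u^{pn}$. Let $e'$ be the basis of $H_1^\dR(B)$ induced by $\varphi^*b$. We have shown that the coordinates of $\fs_{1,\dR}$ and $\fs_{2,\dR}$ with respect to $e'$ agree modulo $\varpi^{pn}$, and $pn\ge n+1$.

It remains to compare $e'$ with $e$. Setting $u=0$ in \eqref{eq-cris}, we obtain from $\varphi^*b$ a basis of $\BD(B_{k[[T]]})(W[[T]])$ whose reduction modulo $p$ is $e'$ modulo $\varpi$. In this basis Frobenius has the matrix $F=\varphi(C(0,T))$, a power series in $T^p$. Let $\Theta\,dT$ be the matrix of the connection. Since Frobenius is horizontal,
\[\frac{dF}{dT}+\Theta F=pT^{p-1}F\varphi(\Theta).\]
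At $T=0$ this gives $\Theta(0)=0$. So the connection matrix of $e'$, like that of $e$, vanishes modulo $(\varpi,T)$. If we write $e'=eU(T)$, it follows that the linear coefficient of $U$ is divisible by $\varpi$. Therefore $U(\varpi^n)\equiv U(0)$ modulo $\varpi^{n+1}$, which proves the proposition.
\end{proof}

\section{Local models and an isomorphism criterion}\label{sec-loc}

\subsection{Local models}\label{subsec-loc}
By \cite[Theorem 1.2]{AGLR} and \cite[Corollary 1.4]{GL24}, the v-sheaf local model of Scholze--Weinstein is represented by a normal flat projective $\CO_E$-scheme $\BM=\BM^\loc_{\CG,\mu}$ with reduced special fiber and an action of $\CG$. Its generic fiber is the flag variety which contains $X$ through the Borel embedding. We use two further properties.
\begin{enumerate}
\item[(M1)] The scheme $\BM$ is equivariantly isomorphic to the base change to $\CO_E$ of $\BM^\loc_{\CG^\ad,\mu^\ad}$; see \cite[Proposition 21.5.1]{SW20}. In particular $\CG$ acts through $\CG^\ad$.
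\item[(M2)] In the situation of Theorem \ref{thm2}, let $\Gr$ be the Grassmannian of summands of $\Lambda$ of half rank. The closed immersion $\BM_E\hookrightarrow\Gr_E$ extends to a finite $\CG$-equivariant morphism $\rho\colon\BM\to\Gr_{\CO_E}$.
\end{enumerate}
In (M2), the morphism exists by functoriality of the v-sheaves and \cite[Proposition 18.4.1]{SW20}. It is proper. It is also injective on $k$-points, because $\BM(k)\subset G(K_0)/\CG(W)\subset\GL(\Lambda)(K_0)/\GL(\Lambda)(W)$. Hence it is finite.

For $\CG'\in\{\CG,\CG^\ad\}$, a \emph{$\CG'$-diagram} on an $\CO_E$-scheme $\sS$ of finite type is a $\CG'$-torsor $\pi\colon\CP\to\sS$ together with a smooth equivariant morphism $q\colon\CP\to\BM$ of the same relative dimension as $\pi$. The following lemma is standard.

\begin{lemma}\label{lem-diagram}
A $\CG$-diagram pushes out to a $\CG^\ad$-diagram. If $\sS$ has a $\CG^\ad$-diagram, then Theorem \ref{thm1}(4) holds for $\sS$ and for every inverse limit of finite \'etale covers of $\sS$.
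\end{lemma}

\begin{proof}
The smooth map $\CP\times\CG^\ad\to\BM$, $(\beta,h)\mapsto h^{-1}q(\beta)$, descends along the $\CG$-torsor $\CP\times\CG^\ad\to\CP\times^\CG\CG^\ad$. This proves the first claim.

For the second, extend scalars to the unramified extension with residue field $\kappa$. By Lang's theorem, $y\in\sS(\kappa)$ lifts to $\tilde y\in\CP(\kappa)$. Put $z=q(\tilde y)$. In the tangent space of the special fiber at $\tilde y$, the kernels of $d\pi$ and $dq$ have the same dimension $r$, so they have a common complement. Choose $r$ functions vanishing at $\tilde y$ whose differentials cut out this complement. At $\tilde y$ their zero locus is \'etale over both $\sS$ and $\BM$. Finally, passing to \'etale covers does not change the henselization at a $\kappa$-point.
\end{proof}

\subsection{Integral points}
Let $\mathcal C$ be the category of complete noetherian local flat $\breve\CO$-algebras with residue field $k$. A \emph{point} of $A\in\mathcal C$ is a local $\breve\CO$-algebra map $A\to\CO_L$ for some $L$. The ring $A[1/p]$ is nonzero and Jacobson, and each of its maximal ideals comes from a point; cf.\ \cite[7.1.9]{dJ95}. In particular, on a flat $\CO_E$-scheme of finite type, every $k$-point lifts to an $\CO_L$-point for some $L$.

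\begin{lemma}\label{lem-extend}
Let $Y$ be a normal flat affine $\CO_E$-scheme of finite type, and $Q$ a quasi-affine $\BZ_p$-scheme of finite type. If $\tau\colon Y_E\to Q$ maps $Y(\CO_L)$ into $Q(\CO_L)$ for all $L$, then $\tau$ extends to $Y$.
\end{lemma}

\begin{proof}
Let $f$ be the pullback of a regular function on $Q$. Suppose that $f$ has a pole along a component of the special fiber. Then $1/f$ is regular and zero at some $k$-point, so $f$ is not integral at a lift of that point. This is impossible, so $f$ is regular on $Y$ by normality. Hence $\tau$ extends to a map from $Y$ to an affine scheme containing $Q$ as an open subscheme. Every $k$-point lifts to an $\CO_L$-point and is therefore mapped into $Q$.
\end{proof}

\begin{prop}\label{prop-crit}
Let $\eta\colon R\to A$ be a morphism in $\mathcal C$ between domains of the same dimension, with $R$ normal. Let $t_1,\dots,t_r\in\fm_A$ be such that $\breve\CO[[t_1,\dots,t_r]]\to A$ is finite, and surjective after inverting $p$. Assume that for all points $x,y\colon A\to\CO_L$ and all $m\ge1$,
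\begin{equation}\label{eq-dist}
x\circ\eta\equiv y\circ\eta\bmod\varpi^m\quad\Longrightarrow\quad x(t_i)\equiv y(t_i)\bmod\varpi^m\ \text{ for all }i.
\end{equation}
Then $\eta$ is an isomorphism.
\end{prop}

\begin{proof}
We first show that $\eta$ is finite. Put $I=\fm_RA$, and note that $p\in I$. Fix a point $x_0\colon A\to\CO_{L_0}$ and let $N=[L_0:K_0]$. Let $x\colon A\to\CO_L$ be any point, with $L\supset L_0$. The maps $x\circ\eta$ and $x_0\circ\eta$ agree modulo $J=x(I)\CO_L+\fm_{L_0}\CO_L$. By \eqref{eq-dist} we get $x(t_i)\in J$, and so
\begin{equation}\label{eq-rad}
x(t_i^N)\in J^N\subset x(I)\CO_L.
\end{equation}
Suppose that $f=t_i^N$ is not in $\sqrt I$. Then $I/f$ generates a proper ideal of $A[I/f]\subset A[1/f]$, and the quotient by this ideal is a quotient of $A$. So $\fm_A$ and $I/f$ generate a maximal ideal with residue field $k$. A point of the completion at this ideal gives a point $x$ of $A$ with $0\neq x(I)\subset\varpi x(f)\CO_L$, contrary to \eqref{eq-rad}. Thus all $t_i$ lie in $\sqrt I$. Hence $A/I$ is artinian and $\eta$ is finite.

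As the dimensions agree, $\eta$ is injective. Let $d$ be its generic degree. Over a nonempty open subset of $\Spec R[1/p]$ the map is finite \'etale of degree $d$. So, for suitable $L$, some point $R\to\CO_L$ has $d$ distinct lifts to $A$. By \eqref{eq-dist} these lifts agree on the $t_i$, hence on $A$. Thus $d=1$, and $R=A$ by normality.
\end{proof}

\section{Integral models of Shimura varieties of abelian type}

We shall use the following fact twice. If $Y'\to Y$ is a finite \'etale morphism of normal flat $\CO_E$-schemes and $Y'_E\to Z\to Y_E$ are finite \'etale maps, the first surjective, then the normalization of $Y$ in $Z$ is finite \'etale over $Y$.

\subsection{Shimura varieties of Hodge type}\label{sec-hodge}
In this subsection we prove Theorem \ref{thm2}.

\subsubsection{Integral models: construction}
A variant of Zarhin's trick lets us assume that $\Lambda$ is self-dual. Choose an integer $m>0$ such that $-m$ is a square in $\BQ_p$. The symmetric form $\langle1,m\rangle$ on $\BQ^2$ is positive definite, and $\BQ_p^2$ has a basis of isotropic vectors $w_1,w_2$ with $\langle w_1,w_2\rangle=1$. Replace $(V,\psi)$ by its tensor product with this form, and $\Lambda$ by $\Lambda w_1\oplus\Lambda^\vee w_2$, where $\Lambda^\vee$ is the dual lattice for $\psi$.

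Put $V_{(p)}=V\cap\Lambda$, and let $\rK'_p$ be the stabilizer of $\Lambda$ in $\GSp(V)(\BQ_p)$. For $\rK=\rK_p\rK^p$ with $\rK^p$ sufficiently small, \cite[Lemma 2.1.2]{Kis10} gives a neat $\rK'=\rK'_p\rK'^p\supset\rK$ such that $\Sh_\rK=\Sh_\rK(\bG,X)$ is a closed subscheme of the Siegel variety of level $\rK'$ over $E$. Let $\sS'$ be the smooth Siegel moduli scheme of this level over $\BZ_p$.

\begin{defn}
Let $\sS_\rK$ be the normalization of the closure of $\Sh_\rK$ in $\sS'_{\CO_E}$, and let $\CA$ be the pullback to $\sS_\rK$ of the universal abelian scheme. Put $\sS_{\rK_p}=\varprojlim_{\rK^p}\sS_\rK$.
\end{defn}

The prime-to-$p$ Siegel tower has finite \'etale transition maps and a Hecke action. Hence $\sS_\rK$ does not depend on $\rK'$, the action of $\bG(\BA_f^p)$ extends, and the transition maps between the $\sS_\rK$ are finite \'etale by the fact above. This proves (1).

\begin{lemma}\label{lem-neron}
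Let $Y$ be a noetherian normal flat $\CO_E$-scheme. A map $Y_E\to\Sh_\rK$ extends to $Y\to\sS_\rK$ if the pullback of $\CA$ extends to an abelian scheme over $Y$, up to prime-to-$p$ isogeny.
\end{lemma}

\begin{proof}
Homomorphisms between abelian schemes over $Y$ extend uniquely from $Y_E$ by \cite[I.2.7]{FC90}, so the polarization extends. The level structure is a section of a finite \'etale scheme, so it extends too. We get a map $Y\to\sS'_{\CO_E}$. It lifts to $\sS_\rK$ because $Y$ is normal and $\sS_\rK\to\sS'_{\CO_E}$ is finite.
\end{proof}

Now let $R$ be as in (2).\footnote{Any homomorphism $E\to R[1/p]$ maps $\CO_E$ into $R$, since $1+\fm_E$ is $\ell$-divisible for $\ell\ne p$.} At a point of $\sS_{\rK_p}(R[1/p])$, the $\ell$-adic Tate module of $\CA$ has trivial Galois action for $\ell\neq p$. By the N\'eron--Ogg--Shafarevich criterion and Lemma \ref{lem-neron}, the point extends over $R$ at every level. The extensions are unique by separatedness. This proves (2).

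\subsubsection{Hodge tensors}
By \cite[Proposition 1.3.2]{Kis10}, the group scheme $\CG\subset\GL(\Lambda)$ is the stabilizer of a tensor $s\in V_{(p)}^\otimes$. The quotient $Q=\GL(\Lambda)/\CG$ is a scheme by \cite[Th\'eor\`eme 4.C]{Ana73}, and $\GL(\Lambda)\to Q$ is smooth. The map $h\mapsto hs$ is a monomorphism from $Q$ to an affine space. Hence $Q$ is quasi-affine by Zariski's main theorem.

Put $\CV=H_1^\dR(\CA)$. Over $\Sh_\rK$ the tensor $s$ has an \'etale realization $s_\et\in(T_p\CA)^\otimes$ and a horizontal de Rham realization $s_\dR\in\CV^\otimes$; see \cite[\S2.2]{Kis10}. For $x\in\sS_\rK(\CO_L)$, put $\fs_x=\fM(x^*s_\et)\in\fM(\CA_x)^\otimes$. The theorem of Blasius--Wintenberger (\cite{Bla94}, \cite[Theorem 5.6.3]{Moo98}) says that the $p$-adic comparison isomorphism takes $x^*s_\et$ to $x^*s_\dR$. So Theorem \ref{thm-kisin} gives
\begin{equation}\label{eq-BW}
\fs_{x,\dR}=x^*s_\dR.
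\end{equation}
The arguments for the next proposition are known; cf.\ \cite[\S\S3.3, 4.2]{KP18} and \cite[\S1.3]{KMS22}. We give them to show that they need no information on the local structure of $\sS_\rK$.

\begin{prop}\label{prop-tensors}
\begin{enumerate}[label=(\arabic*)]
\item The tensor $s_\dR$ extends to $\sS_\rK$. The scheme $\CP_\rK$ of isomorphisms $\Lambda\otimes\CO\simeq\CV$ taking $s$ to $s_\dR$ is a $\CG$-torsor over $\sS_\rK$.
\item If $x,y\in\sS_\rK(\CO_L)$ lift the same point $z\in\sS_\rK(k)$, then $\fs_{x,0}=\fs_{y,0}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $x\in\sS_\rK(\CO_L)$. We may identify $(T_p\CA_x,x^*s_\et)$ with $(\Lambda,s)$, so the Galois group acts through a crystalline representation into $\CG(\BZ_p)$. Applying $\fM$ gives an exact tensor functor from representations of $\CG$ to vector bundles on the punctured spectrum of $\fS$, that is, a $\CG$-torsor there \cite{Bro13}. By \cite[Corollary 1.2]{Ans22}, torsors under parahoric group schemes extend from the punctured spectrum to $\Spec\fS$. As $\fS$ is strictly henselian, our torsor is trivial. Isomorphisms of free $\fS$-modules extend over the closed point, so $(\fM(\CA_x),\fs_x)\simeq(\Lambda\otimes\fS,s)$. By \eqref{eq-BW}, we get $(x^*\CV,x^*s_\dR)\simeq(\Lambda\otimes\CO_L,s)$.

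Now trivialize $\CV$ on an affine open $Y\subset\sS_\rK$. By the complex uniformization, $s_\dR$ defines a map $\tau\colon Y_E\to Q$. We have just seen that $\tau$ preserves $\CO_L$-points. It extends to $Y$ by Lemma \ref{lem-extend}, and $\CP_\rK|_Y$ is the pullback of the torsor $\GL(\Lambda)\to Q$.

(2) The completed local ring $A$ of $\sS_{\rK,\breve\CO}$ at $z$ is a normal domain. Its rigid generic fiber is smooth, and it is connected by \cite[7.3.5]{dJ95}. On this space the Berthelot--Ogus isomorphisms form a horizontal trivialization $\CV\simeq\BD(\CA_z)(W)\otimes\CO$; see \cite[2.9]{BO83}. The section $s_\dR-\fs_{x,0}\otimes1$ is horizontal and vanishes at $x$, so it is zero. Evaluating at $y$ gives the claim.
\end{proof}

\subsubsection{Integral models: properties}
Pulling back the Hodge filtration defines a map $\CP_\rK\to\Gr_{\CO_E}$ whose generic fiber factors through $\BM_E$. Since $\CP_\rK$ is normal and flat and $\rho$ is finite, this map lifts uniquely to a $\CG$-equivariant morphism $q\colon\CP_\rK\to\BM$.

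\begin{prop}\label{prop-smooth}
The morphism $q$ is smooth of relative dimension $\dim G$.
\end{prop}

\begin{proof}
On generic fibers, $q$ is an equivariant map from a smooth variety to a homogeneous space in characteristic zero, and $\dim\Sh_\rK=\dim\BM_E$. So the assertion holds there.

Let $z\in\sS_\rK(k)$, and let $A$ be the completed local ring of $\sS_{\rK,\breve\CO}$ at $z$. Let $D=W[[t_1,\dots,t_r]]$ be the completed local ring of $\sS'_W$ at the image of $z$. By construction, $\breve\CO[[t_1,\dots,t_r]]\to A$ is finite, and surjective after inverting $p$.

Choose a trivialization $e\colon\Lambda\otimes D\simeq\CV_D$ of the de Rham homology of the universal abelian scheme, with connection matrix $\sum\Theta_i\,dt_i$. After replacing $e$ by $e(1-\sum\Theta_it_i)$, we may assume that the $\Theta_i$ vanish modulo $\fm_D$. The Hodge filtration defines $j\colon\Spec D\to\Gr_W$. The differential of $j$ at the closed point is then the Kodaira--Spencer map of $\sS'$, which is injective \cite[III.9]{FC90}. Hence
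\begin{equation}\label{eq-KS}
j^*\colon\widehat\CO_{\Gr_W,j(z)}\longrightarrow D\quad\text{is surjective.}
\end{equation}

In the trivialization $e$, the tensor $s_\dR$ is a point $\tau\in Q(A)$. Choose a section $\sigma$ of the smooth map $\GL(\Lambda)\to Q$ over the completed local ring of $Q_W$ at $\tau(z)$, and put $h=\sigma\circ\tau\in\GL(\Lambda)(A)$. Then $eh\in\CP_\rK(A)$. The point $\eta=q(eh)\in\BM(A)$ satisfies
\begin{equation}\label{eq-j}
j=h\cdot\rho(\eta)\quad\text{in }\Gr(A).
\end{equation}
We view $\eta$ as a map $R\to A$, where $R$ is the completed local ring of $\BM_{\breve\CO}$ at $\eta(z)$. Both rings are normal domains of dimension $1+\dim\BM_E$.

Let us verify \eqref{eq-dist}. Let $x,y$ be points of $A$ with $\eta(x)\equiv\eta(y)$ modulo $\varpi^m$. We show by induction on $n\le m$ that $x(t_i)\equiv y(t_i)$ modulo $\varpi^n$. The case $n=1$ is trivial. Suppose that $n<m$ and $y(t_i)=x(t_i)+\varpi^nw_i$ with $w_i\in\CO_L$. Pull back the universal abelian scheme and $e$ along
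\[D\longrightarrow\CO_L[[T]],\qquad t_i\longmapsto x(t_i)+w_iT.\]
The fibers at $T=0$ and $T=\varpi^n$ are $\CA_x$ and $\CA_y$. By Proposition \ref{prop-tensors}(2), we may apply Proposition \ref{prop-key} to $\fs_x$ and $\fs_y$. In view of \eqref{eq-BW}, and since $Q$ maps monomorphically to the space of tensors, we get $\tau(x)\equiv\tau(y)$ modulo $\varpi^{n+1}$. The same congruence follows for $h$, then for $j$ by \eqref{eq-j}, and then for the $t_i$ by \eqref{eq-KS}. This completes the induction.

By Proposition \ref{prop-crit}, the map $\eta\colon R\to A$ is an isomorphism. The section $eh$ therefore identifies the completion of $q$ at $(eh)(z)$ with the action map
\[\Spf R\times\widehat\CG\longrightarrow\Spf R,\qquad(w,g)\longmapsto g^{-1}w.\]
This map is isomorphic to the first projection. So $q$ is smooth of relative dimension $\dim G$ at $(eh)(z)$, and by equivariance along the whole fiber over $z$.
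\end{proof}

Thus $(\CP_\rK,q)$ is a $\CG$-diagram. These diagrams are compatible with change of $\rK^p$ and with the action of $\bG(\BA_f^p)$, because $\CV$, $s_\dR$ and the Hodge filtration are. Let $\CP^\ad_\rK$ be the pushout to $\CG^\ad$. Lemma \ref{lem-diagram} and passage to the limit give (3) and (4). Theorem \ref{thm2} is proved.

\subsection{Shimura varieties of abelian type}\label{sec-ab}
In this subsection we write $(\bG_2,X_2)$, $E_2$ and $\rK_{2,p}$ for the data of Case (A), and $(\bG^\ad,X^\ad)$ for the adjoint datum. By Bruhat--Tits theory, the assumption on $\rK_{2,p}$ singles out a reductive model $\CH^\ad$ of $G^\ad$ and a parabolic subgroup $P^\ad\subset\CH^\ad_{\BF_p}$. Every unramified group $G'$ with adjoint group $G^\ad$ has a corresponding reductive model $\CH'$. Its parahoric group scheme $\CG'$ is the dilatation of $\CH'$ along the preimage of $P^\ad$. For all such groups we take $\CG'(\BZ_p)$ as the level at $p$. For $G'=G_2$ this is $\rK_{2,p}$.

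\subsubsection{Hodge type lifts}

\begin{lemma}\label{lem-lift}
There is a Shimura datum $(\bG,X)$ of Hodge type with adjoint datum $(\bG^\ad,X^\ad)$ such that:
\begin{enumerate}[label=(\arabic*)]
\item $\bG^\der\to\bG^\ad$ factors through $\bG_2^\der$, and $X$ and $X_2$ share a connected component $X^+\subset X^\ad$;
\item $G$ is unramified, and $(\bG,X)$ and $(\bG^\ad,X^\ad)$ have the same completed reflex field $E$;
\item the hypothesis of Theorem \ref{thm2} holds for $\CG$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an imaginary quadratic field $\bF$ in which $p$ splits. Apply \cite[2.3.10]{Del79} to each $\BQ$-simple factor of $(\bG^\ad,X^\ad)$. As CM extension of its totally real field take the compositum with $\bF$, and as partial CM type take the one induced by a fixed embedding of $\bF$. We obtain Hodge type lifts $\mathbf H_i$ whose reflex fields lie in $\bE^\ad\bF$, where $\bE^\ad$ is the adjoint reflex field. The group $\mathbf H_i^\der$ is simply connected, except in type $D^{\mathbb H}$, where it is the largest cover allowed in a Hodge type datum. So $\prod\mathbf H_i^\der$ covers $\bG_2^\der$; cf.\ \cite[Lemma 3.4.13]{Kis10}.

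Let $\bG\subset\prod\mathbf H_i$ be the smallest $\BQ$-subgroup which contains $\prod\mathbf H_i^\der$ and through which the Hodge homomorphism factors. The similitude characters of the $\mathbf H_i$ agree on $\bG$, so we get a datum of Hodge type. The torus $\bG/\bG^\der$ is generated by the Galois conjugates of the Hodge cocharacter, and $\bE^\ad\bF$ is unramified at $p$. This gives (2). Conjugating $X$ by a suitable element of $\bG^\ad(\BQ)$ gives (1).

For (3), take a Hodge embedding and an $\CH$-stable lattice $\Lambda_0\subset V_{\BQ_p}$. The group $G_{\overline\BQ_p}$ has no normal subgroup $\mathrm{SO}_{2m+1}$, so $\CH\to\GL(\Lambda_0)$ is a closed immersion by \cite[Corollary 1.3]{PY06}. The parabolic $P\subset\CH_{\BF_p}$ is defined by a cocharacter. This cocharacter also defines a flag in $\Lambda_0/p$, whose stabilizer $P'$ satisfies $P'\cap\CH_{\BF_p}=P$ as schemes. So the ideal of $P'$ surjects onto that of $P$, and $\CG$ is closed in the dilatation of $\GL(\Lambda_0)$ along $P'$. Let $\Lambda_0,\dots,\Lambda_c$ be the preimages in $\Lambda_0$ of the members of the flag. In a basis adapted to the flag, the coordinate ring of the last dilatation is generated by $\det^{-1}$ and the matrix coefficients of the $\Lambda_i$. Hence $\CG$ is closed in $\GL(\bigoplus\Lambda_i)$, and we use the diagonal Hodge embedding on $V^{c+1}$.
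\end{proof}

\begin{lemma}\label{lem-comp}
Let $(\bG',X')$ be a Shimura datum with adjoint datum $(\bG^\ad,X^\ad)$, with $G'$ unramified and $X^+\subset X'$. Every complex point of $\Sh_{\rK'}(\bG',X')$ has the form $[x,a]$ with $x\in X^+$ and $a\in\bG'(\BA_f^p)$. Every geometric connected component is defined over $\BQ_p^\ur$.
\end{lemma}

\begin{proof}
The first claim follows from the density of $\bG'(\BQ)$ in $\bG'(\BR)\times\bG'(\BQ_p)$, which holds for groups unramified at $p$ by \cite[Corollaire 3.5]{San81}. At hyperspecial level the second claim is \cite[Proposition 2.2.4]{Kis10}, a consequence of Deligne's reciprocity law. The group $\CH'(\BZ_p)$ is generated by $\CG'(\BZ_p)$ and the image of the $\BZ_p$-points of the simply connected cover of $\CH'^\der$. By strong approximation, the two levels therefore have the same set of components.
\end{proof}

\subsubsection{The adjoint action}
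Fix $(\bG,X)$ as in Lemma \ref{lem-lift}, and use the notation of \S\ref{sec-hodge} for it. A bar denotes the image in $\bG^\ad$. Let $\gamma\in\bG^\ad(\BQ)\cap\bG^\ad(\BR)^+\cap\rK^\ad_p$ and $g\in\bG(\BA_f^p)$. By functoriality of canonical models, the formula
\[\delta_{\gamma,g}[x,a]=[\gamma x,\gamma(a)g]\]
defines an $E$-automorphism of $\Sh_{\rK_p}(\bG,X)$. These automorphisms form a group. On the adjoint tower, $\delta_{\gamma,g}$ lies over right translation by $\nu=\gamma^{-1}\bar g\in\bG^\ad(\BA_f^p)$.

The complex points of $\CP^\ad_\rK$ are the classes $[x,c,a]$ in $\bG(\BQ)\backslash X\times\bG^\ad(\BC)\times\bG(\BA_f)/\rK$, and $q[x,c,a]=c^{-1}x$. All our schemes are flat, reduced and separated, so identities between morphisms can be checked on complex points.

\begin{lemma}\label{lem-action}
The map $\delta=\delta_{\gamma,g}$ extends to an automorphism of $\sS_{\rK_p}$. It lifts to an automorphism of the $\CG^\ad$-diagram, given over $\BC$ by $[x,c,a]\mapsto[\gamma x,\gamma c,\gamma(a)g]$.
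\end{lemma}

\begin{proof}
Put $B=\End_\bG(V)\cap\End(V_{(p)})$. Let $N$ be the right $B$-module of those $\theta\in\End(V_{(p)})$ with $\theta h=\gamma(h)\theta$ for all $h\in\bG$. Over the integers $\CO'$ of a finite extension of $\BQ_p$, the element $\gamma$ lifts to $\CH(\CO')$. The lift reduces into $P$ modulo $p$, so it lies in $\CG(\CO')$, and it is an element of $N\otimes\CO'$ with unit determinant. Hence the elements of $N$ with unit determinant form a torsor under the unit group scheme of $B$, which is smooth with connected fibers. By Lang's theorem this torsor has an $\BF_p$-point. Any lift of it is an element $\theta\in N\cap\GL(V_{(p)})$.

Over $\BC$, the map $\theta$ is an isomorphism of variations of $\BZ_{(p)}$-Hodge structure. So it defines a prime-to-$p$ quasi-isogeny
\[\alpha\colon\CA\longrightarrow\delta^*\CA.\]
In terms of the level structures, $\alpha$ acts on $V\otimes\BA_f^p$ by the constant matrix $g^{-1}\theta$. This property determines $\alpha$, so $\alpha$ is defined over $E$. By Lemma \ref{lem-neron}, applied at finite levels, $\delta$ extends to $\sS_{\rK_p}$. So do $\delta^{-1}$ and, by normality, $\alpha$. The required lift is induced by $(\beta,h)\mapsto(\alpha\beta\theta^{-1},\gamma h)$ on $\CP\times\CG^\ad$. Over $\BC$ this is the stated formula, which shows that it respects the tensors and $q$.
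\end{proof}

Call a compact open subgroup of $\bG^\ad(\BA_f^p)$ \emph{small} if its image in $\bG^\ad(\BQ_\ell)$ is torsion free for some $\ell\ne p$. The associated arithmetic groups are then torsion free, so a small subgroup acts freely on $\Sh_{\rK_p^\ad}(\bG^\ad,X^\ad)$.

\begin{lemma}[{cf.\ \cite[Proposition 3.4.6]{Kis10}}]\label{lem-free}
Suppose that $\nu=\gamma^{-1}\bar g$ lies in a small subgroup $\rK^{\ad,p}$. If $\delta=\delta_{\gamma,g}$ fixes a $\BC$-point or a $k$-point $z$ of $\sS_{\rK_p}$, then $\delta$ is the identity.
\end{lemma}

\begin{proof}
It suffices to show that $g\in\bG(\BQ)\cap\rK_p$ and $\bar g=\gamma$, for then $\delta[x,a]=[gx,ga]=[x,a]$. If $z=[x,a]$ is a $\BC$-point, then $\nu=1$ by freeness, and $[\gamma x,ga]=[x,a]$ gives $g\in\bG(\BQ)\cap\rK_p$.

Let $z$ be a $k$-point. Choose $\rK^p$ normalized by $\rK^{\ad,p}$ and mapping into it. Then $\delta$ induces an automorphism of the finite \'etale cover $\Sh_\rK\to\Sh_{\rK^\ad}(\bG^\ad,X^\ad)$. So some power $\delta^m$, $m\ge1$, is an automorphism of the pro-\'etale cover $\sS_{\rK_p}\to\sS_\rK$. As it fixes $z$, it fixes an $\CO_L$-point lifting $z$. Projecting to the adjoint tower gives $\nu^m=1$. Hence $\nu_\ell=1$ for some $\ell\ne p$.

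Keep the notation of the previous proof. The ring $B$ acts on $\CA$ up to prime-to-$p$ isogeny, by the argument used for $\alpha$. A point of $\CP$ identifies the $B$-module $H_1^\dR(\CA_z)$ with $\Lambda\otimes k$, on which $B/p$ acts faithfully. So $B$ is saturated in $B'=\End(\CA_z)\otimes\BZ_{(p)}$. As $B'\otimes\BQ_\ell$ embeds in $\End(V_{\BQ_\ell})$, we get $B'\cap(B\otimes\BQ_\ell)=B$. Now $\alpha_z\in B'^\times$ acts on $V_{\BQ_\ell}$ by $g_\ell^{-1}\theta$, which commutes with $\bG$ because $\nu_\ell=1$. Thus $\alpha_z\in B^\times$. It follows that $g=\theta\alpha_z^{-1}$ lies in $\GL(V_{(p)})\cap\bG(\BA_f^p)=\bG(\BQ)\cap\rK_p$, and that $\bar g=\gamma$.
\end{proof}

Let $\rK^\ad=\rK^\ad_p\rK^{\ad,p}$ with $\rK^{\ad,p}$ small. For $b\in\bG^\ad(\BA_f^p)$ and $\rK^p$ mapping into $b\rK^{\ad,p}b^{-1}$, we have a finite \'etale map
\[f_b\colon\Sh_\rK\longrightarrow\Sh_{\rK^\ad}(\bG^\ad,X^\ad),\qquad[x,a]\longmapsto[x,\bar ab].\]
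The images of these maps cover the target, by Lemma \ref{lem-comp}.

\begin{prop}\label{prop-adjoint}
The varieties $\Sh_{\rK^\ad}(\bG^\ad,X^\ad)$ have flat normal quasi-projective models $\sS_{\rK^\ad}$ over $\CO_E$ which carry $\CG^\ad$-diagrams. The maps $f_b$, the transition maps and the prime-to-$p$ Hecke operators extend to finite \'etale morphisms compatible with the diagrams.
\end{prop}

\begin{proof}
Suppose that $f_b[x,a]=f_{b'}[x',a']$, with representatives as in Lemma \ref{lem-comp}. Then there is $\gamma\in\bG^\ad(\BQ)\cap\rK^\ad_p$ with $x'=\gamma x$ and $\bar a'b'\in\gamma\bar ab\rK^{\ad,p}$. It preserves $X^+$, so it lies in $\bG^\ad(\BR)^+$. For $g=\gamma(a)^{-1}a'$ and $\delta=\delta_{\gamma,g}$ we obtain
\begin{equation}\label{eq-glue}
\delta[x,a]=[x',a'],\qquad \nu b'\in b\rK^{\ad,p},\qquad f_{b'}\circ\delta=f_b.
\end{equation}
The formula $[x,c,a]\mapsto[x,c,\bar ab]$ identifies $\CP^\ad_\rK(\BC)$ with the pullback under $f_b$ of the bundle
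\begin{equation}\label{eq-an}
\bG^\ad(\BQ)\backslash X^\ad\times\bG^\ad(\BC)\times\bG^\ad(\BA_f)/\rK^\ad.
\end{equation}
Whenever $\nu b'\in b\rK^{\ad,p}$, the lift of $\delta$ in Lemma \ref{lem-action} respects the identifications for $b$ and $b'$.

Fix $b$, and take $\rK^p$ normalized by $b\rK^{\ad,p}b^{-1}$. The $\delta_{\gamma,g}$ with $\nu\in b\rK^{\ad,p}b^{-1}$ induce a group $\Delta_b$ of automorphisms of $\sS_\rK$. They preserve $f_b$, so $\Delta_b$ is finite. By \eqref{eq-glue} with $b'=b$, it is transitive on the fibers of $f_b$. If an element of $\Delta_b$ fixes a $\BC$-point or a $k$-point, then after changing $g$ by an element of $\rK^p$ it fixes a point of $\sS_{\rK_p}$. So $\Delta_b$ acts freely, by Lemma \ref{lem-free}. The compatibility with \eqref{eq-an} shows that the lifts define an action of $\Delta_b$ on $\CP^\ad_\rK$. Hence $\sS_\rK/\Delta_b$ is a flat normal model of the image of $f_b$, with the $\CG^\ad$-diagram $\CP^\ad_\rK/\Delta_b$. It does not depend on $\rK^p$.

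If the images of $f_b$ and $f_{b'}$ meet, then by \eqref{eq-glue} they coincide, and $\delta$ identifies the two models and their diagrams, compatibly with \eqref{eq-an}. Let $\sS_{\rK^\ad}$ be the disjoint union of the models of the distinct images. The composite of some $f_b$ with a transition map or a Hecke operator is again of the form $f_{b'}$. The remaining assertions follow from this by \'etale descent.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm1} in Case (A)}
Let $\rK_2^p$ be neat, with image in a small subgroup $\rK^{\ad,p}$. Note that $E\subset E_2\subset\BQ_p^\ur$. Define $\sS_{\rK_2}$ to be the normalization of $\sS_{\rK^\ad}\otimes\CO_{E_2}$ in $\Sh_{\rK_2}(\bG_2,X_2)$. It does not depend on $\rK^{\ad,p}$, and $\bG_2(\BA_f^p)$ acts on the resulting tower.

\emph{The map $\sS_{\rK_2}\to\sS_{\rK^\ad}\otimes\CO_{E_2}$ is finite \'etale.} We may check this over the integers of $\BQ_p^\ur$. By Lemma \ref{lem-comp} and Hecke translation, it is enough to treat the component $Y_2$ containing the image of $X^+\times\{1\}$.

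Let $\bG_3$ be the neutral component of $\bG\times_{\bG^\ad}\bG_2$, with the Shimura datum determined by $X^+$. It is unramified at $p$, and $\bG_3^\der=\bG^\der$. Choose a neat compact open $\mathrm U\subset\bG_3(\BA_f^p)$ mapping into $\rK_2^p$. Choose a sufficiently small neat $\rK^p$, mapping into $\rK^{\ad,p}$, with $\rK^p\cap\bG^\der(\BA_f^p)\subset\mathrm U$. Let $\rK_3^p$ be the preimage of $\rK^p$ in $\mathrm U$. Since $(\bG,X)$ is of Hodge type, the arithmetic subgroups of $\bG/\bG^\der$ are finite. By neatness, $\bG(\BQ)\cap\rK$ therefore lies in $\bG^\der(\BQ)$, and so in $\bG_3(\BQ)\cap\rK_3$. It follows that the map $Y_3\to Y$ between the neutral components for $\bG_3$ and $\bG$ is an isomorphism. By Lemma \ref{lem-comp} we get maps
\[Y\simeq Y_3\twoheadrightarrow Y_2\longrightarrow\Sh_{\rK^\ad}(\bG^\ad,X^\ad)\]
over $\BQ_p^\ur$, with composite $f_1$. As $f_1$ extends to a finite \'etale map of integral models, the claim follows.

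The transition maps between the $\sS_{\rK_2}$ are therefore finite \'etale, which gives (1). Pulling back the diagrams of Proposition \ref{prop-adjoint} and using (M1) gives (3). Lemma \ref{lem-diagram} gives (4).

It remains to prove (2). Put $F=R[1/p]$ and let $y\in\Sh_{\rK_{2,p}}(\bG_2,X_2)(F)$. Since $\sS_{\rK_2}$ is separated and finite over $\sS_{\rK^\ad}$, it suffices to extend the image $y^\ad\in\sS_{\rK^\ad}(F)$ over $R$. Write $y^\ad=f_b(y')$ with $y'\in\Sh_\rK(F')$ and $F'/F$ finite, and lift $y'$ to $\tilde y\in\Sh_{\rK_p}(\bG,X)(\overline F)$. The group $\Gal(\overline F/F')$ acts on $\tilde y$, and on the prime-to-$p$ Tate module of $\CA_{y'}$, through $\rK^p$. The image of $\tilde y$ in the adjoint tower is a Hecke translate of the image of $y$, so it is Galois invariant. As small subgroups act freely, the Galois action is through the center of $\bG$, which has no nontrivial unipotent elements.

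By the semistable reduction theorem \cite[\S7.4]{BLR90}, after enlarging $F'$ we may assume that $\CA_{y'}$ is semistable over a discrete valuation ring $R'$ of $F'$ dominating $R$. Inertia then acts unipotently on the $\ell$-adic Tate module, hence trivially, so the reduction is good. By Lemma \ref{lem-neron}, $y'$ extends over $R'$. Thus $y^\ad$ extends over $R'$, and so over $R=R'\cap F$. \qed

\subsection{Integral models of unitary Shimura varieties}\label{sec-unitary}
We finally prove Theorem \ref{thm1} in Case (B). Write $\bG=\GU(V,\mathbf h)$, where $(V,\mathbf h)$ is a hermitian space over an imaginary quadratic field $\bF$. For $0\ne a\in\bF$ with $\bar a=-a$, the alternating form $\operatorname{Tr}_{\bF/\BQ}(a\mathbf h)$ gives a Hodge embedding on $V$.

Hermitian forms of dimension $n$ over $\bF\otimes\BQ_2$ are classified by their discriminants. As $n$ is odd, a scalar multiple of $\mathbf h_{\BQ_2}$ is split. For a split form, \cite[Theorems 1.1 and 3.9]{Y2} show that a special parahoric subgroup is the stabilizer of a lattice $\Lambda\subset V_{\BQ_2}$, and identify its parahoric group scheme with a group scheme of similitudes of $\Lambda$, which is closed in $\GL(\Lambda)$. This is the hypothesis of Theorem \ref{thm2}. \qed

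\begin{thebibliography}{AGLR}

\bibitem[Ana73]{Ana73} S.~Anantharaman, \emph{Sch\'emas en groupes, espaces homog\`enes et espaces alg\'ebriques sur une base de dimension 1}, M\'em. Soc. Math. France 33 (1973).

\bibitem[Ans22]{Ans22} J.~Ansch\"utz, \emph{Extending torsors on the punctured $\Spec(A_{\inf})$}, J. Reine Angew. Math. 783 (2022).

\bibitem[AGLR]{AGLR} J.~Ansch\"utz, I.~Gleason, J.~Louren\c{c}o and T.~Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.

\bibitem[BO83]{BO83} P.~Berthelot and A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).

\bibitem[BMS18]{BMS18} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[Bla94]{Bla94} D.~Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, in Motives, Proc. Sympos. Pure Math. 55, Part 2, 1994.

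\bibitem[BLR90]{BLR90} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[Bro13]{Bro13} M.~Broshi, \emph{$G$-torsors over a Dedekind scheme}, J. Pure Appl. Algebra 217 (2013).

\bibitem[dJ95]{dJ95} A.~J.~de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).

\bibitem[Del79]{Del79} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2, 1979.

\bibitem[FC90]{FC90} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[GL24]{GL24} I.~Gleason and J.~Louren\c{c}o, \emph{Tubular neighborhoods of local models}, Duke Math. J. 173 (2024).

\bibitem[KM16]{KM16} W.~Kim and K.~Madapusi Pera, \emph{$2$-adic integral canonical models}, Forum Math. Sigma 4 (2016).

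\bibitem[Kis10]{Kis10} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[KMS22]{KMS22} M.~Kisin, K.~Madapusi Pera and S.~W.~Shin, \emph{Honda--Tate theory for Shimura varieties}, Duke Math. J. 171 (2022).

\bibitem[KP18]{KP18} M.~Kisin and G.~Pappas, \emph{Integral models of Shimura varieties with parahoric level structure}, Publ. Math. IH\'ES 128 (2018).

\bibitem[KPZ]{KPZ} M.~Kisin, G.~Pappas and R.~Zhou, \emph{Integral models of Shimura varieties with parahoric level structure, II}, arXiv:2409.03689.

\bibitem[Lau14]{Lau14} E.~Lau, \emph{Relations between Dieudonn\'e displays and crystalline Dieudonn\'e theory}, Algebra Number Theory 8 (2014).

\bibitem[MY]{MY} K.~Madapusi and A.~Youcis, \emph{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.

\bibitem[Moo98]{Moo98} B.~Moonen, \emph{Models of Shimura varieties in mixed characteristics}, in Galois representations in arithmetic algebraic geometry, Cambridge Univ. Press, 1998.

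\bibitem[PR24]{PR24} G.~Pappas and M.~Rapoport, \emph{$p$-adic shtukas and Shimura varieties}, Camb. J. Math. 12 (2024).

\bibitem[PY06]{PY06} G.~Prasad and J.-K.~Yu, \emph{On quasi-reductive group schemes}, J. Algebraic Geom. 15 (2006).

\bibitem[RZ96]{RZ96} M.~Rapoport and Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.

\bibitem[San81]{San81} J.-J.~Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. 327 (1981).

\bibitem[SW20]{SW20} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, 2020.

\bibitem[Tak]{Tak} Y.~Takaya, \emph{Relative representability and parahoric level structures}, arXiv:2402.07135.

\bibitem[Y1]{Y1} J.~Yang, \emph{$2$-adic integral models of some Shimura varieties with parahoric level structure}, arXiv:2301.12981.

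\bibitem[Y2]{Y2} J.~Yang, \emph{Wildly ramified unitary local models for special parahorics. The odd dimensional case}, arXiv:2406.16774.

\end{thebibliography}
\end{document}
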